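\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}{\widehat h}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Greatest common divisors along orbits]{Greatest common divisors along orbits of polarized endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Phi$ be a polarized endomorphism of a smooth projective variety over a global field of any characteristic. Let $Y$ be a subscheme of codimension at least two that contains no subvariety totally invariant under an iterate of $\Phi$. We prove that along every Zariski dense orbit the generalized greatest common divisor $h_Y(\Phi^n(x))$ is negligible compared with the height of $\Phi^n(x)$, for $n$ outside a set of Banach density zero. This follows from an averaged height inequality valid for algebraic points of arbitrary degree. In positive characteristic the exceptional set can be infinite. For a pair of non-special rational functions over $\Qb$ we show that there are at most $c\log^2T$ exceptional $n\le T$, where $c$ does not depend on the starting point. The proofs do not use Vojta's conjecture.
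\end{abstract}

\maketitle

\section{Introduction}

Greatest common divisors of terms of two rapidly growing sequences have been studied intensively since the paper of Bugeaud, Corvaja, and Zannier \cite{BCZ}. They proved that
$$\log\gcd(a^n-1,b^n-1)=o(n)$$
for multiplicatively independent integers $a,b\ge2$. The dynamical form of the problem asks whether
\begin{equation}\label{gcd}
\log\gcd\big(f^n(a)-\alpha,\ g^n(b)-\beta\big)=o(d^n),
\end{equation}
where $f^n$ and $g^n$ are the iterates of rational functions $f$ and $g$ of degree $d\ge2$, and the orbit of $(a,b)$ under $(f,g)$ is Zariski dense.

Silverman \cite{S1}, \cite{S3} interpreted greatest common divisors as heights $h_Y$ associated with subschemes $Y$ of codimension at least two. Thus \eqref{gcd} is a case of a general problem. Let $X$ be a smooth projective variety and $\Phi:X\to X$ a {\it polarized endomorphism}, that is, a morphism with $\Phi^*L\cong L^d$ for an ample line bundle $L$ and an integer $d\ge2$. Let $\hh$ be the corresponding canonical height, so that $\hh\circ\Phi=d\,\hh$. One asks whether
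\begin{equation}\label{gen}
h_Y(\Phi^n(x))=o(d^n)
\end{equation}
for points $x$ with Zariski dense orbit. Some condition on $Y$ is needed, as is shown by $f=g=z^2$, $(a,b)=(2,6)$, $\alpha=\beta=0$. We call an irreducible subvariety $W$ {\it exceptional} if $\Phi^{-l}(W)=W$ for some $l\ge1$. For points of $\PP^1$ this is the usual notion.

Over number fields, Huang \cite{H} deduced \eqref{gcd} from Vojta's conjecture when $\alpha$ and $\beta$ are not exceptional and the orbit is generic, meaning that it meets every proper closed subset in a finite set. Matsuzawa \cite{M1} deduced \eqref{gen} for generic orbits from the same conjecture, assuming that the multiplicities of $\Phi^n$ over $Y$ grow at an exponential rate less than $d$. Later he proved an unconditional theorem for maps satisfying an inequality between dynamical and arithmetic degrees \cite{M3}. As he points out, this inequality excludes all polarized endomorphisms. Results outside a set of density zero for the contribution of a single place are given in \cite{M2}.

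In this paper, we treat the polarized case without any conjecture. Our first result concerns averages along orbits. By a global field we mean a number field or the function field of a curve over a finite field.

\begin{theorem}\label{main1}
Let $K$ be a global field, $X$ a smooth projective variety over $\overline K$, and $\Phi$ an endomorphism of $X$ with $\Phi^*L\cong L^d$, where $L$ is ample and $d\ge2$. Let $Y\subset X$ be a closed subscheme of codimension at least two containing no exceptional subvariety. Then for every $\eps>0$ there exist an integer $\ell\ge1$, a constant $c$, and a proper closed subset $Z\subset X$ such that
\begin{equation}\label{aver}
\frac1\ell\sum_{k=0}^{\ell-1}\frac{h_Y(\Phi^k(x))}{d^k}\le\eps\,\hh(x)+c
\end{equation}
for all $x\in X(\overline K)\setminus Z$.
\end{theorem}

Notice that neither the degree nor the discriminant of the field of definition of $x$ appears in \eqref{aver}. We set $h_Y=\infty$ on $Y$. A set of integers has {\it Banach density zero} if its proportion in an interval tends to zero as the length of the interval tends to infinity.

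\begin{corollary}\label{main2}
In the setting of Theorem \ref{main1}, let $x\in X(\overline K)$ have a Zariski dense orbit. Then for every $\eps>0$ the set of $n$ such that $h_Y(\Phi^n(x))>\eps d^n$ has Banach density zero.
\end{corollary}

The condition on $Y$ is weaker than the one in \cite{M1}. In this generality the exceptional set cannot be removed, since in characteristic $p$ it may contain all large powers of $p$ (Remark \ref{charp}).

As an illustration, let $f,g\in\mathbb Z[z]$ have degree $d\ge2$, with $f$ not a monomial, and let $a,b\in\mathbb Z$. If $f^n(a)$ divides $g^n(b)$ for all $n$, or only for a set of $n$ of positive density, then the orbit of $(a,b)$ lies on an algebraic curve. Indeed, otherwise $\log|f^n(a)|\gg d^n$, and Corollary \ref{main2} for the non-exceptional point $Y=(0,0)$ gives a contradiction.

For the original problem \eqref{gcd} we prove much more. A rational function of degree $d\geq 2$ is called {\it special} if it is a Latt\`es map or is conjugate to $z^{\pm d}$ or $\pm T_d$, where $T_d$ is the Chebyshev polynomial.

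\begin{theorem}\label{main3}
Let $f,g\in\Qb(z)$ be non-special rational functions of degree $d\ge2$, and set $F=(f,g)$ and $\hh(a,b)=\hh_f(a)+\hh_g(b)$. Let $Q=(\alpha,\beta)$ be an algebraic point with $\alpha$ not exceptional for $f$ and $\beta$ not exceptional for $g$. Then for every $\eps>0$ there exists a constant $c$ such that
$$\#\big\{0\le n\le T:\ h_Q(F^n(P))>\eps d^n\max(1,\hh(P))\big\}\le c\log^2T$$
for all $T\ge2$ and all $P\in(\PP^1\times\PP^1)(\Qb)$ with Zariski dense orbit.
\end{theorem}

We do not prove that over a number field the exceptional set is finite. The preprint \cite{V}, which proves Vojta's conjecture for blowups of abelian surfaces, mentions recently announced proofs of the general conjecture. We have not verified them. If they are confirmed, the theorems of \cite{H} and \cite{M1} will give finiteness for each single orbit satisfying their hypotheses. Those theorems do not cover positive characteristic, our weaker condition on $Y$, or constants that are uniform over all algebraic points.

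The paper is organized as follows. In the second section, we collect facts about heights and quote two finiteness theorems for symmetries of rational functions. In the third section, we prove Theorem \ref{main1} and Corollary \ref{main2}. The idea of bounding $h_Y$ by means of a section vanishing along $\Phi^{-k}(Y)$ is used in \cite{M3}, where it is traced to Garc\'ia-Fritz and Pasten. For a polarized map it gives only $O(d^n)$. We use one section that vanishes along $m$ different preimages, and this costs a factor of order $\sqrt m$ rather than $m$. In the fourth section, we bound the length of a chain of curves $C\to F(C)\to\dots\to F^k(C)$ in terms of the degrees of its two ends. In the fifth section, we combine this bound with auxiliary polynomials and prove Theorem \ref{main3}.

\section{Heights and symmetries}

\subsection{Local heights}
We use standard facts about heights and canonical heights (see \cite{BG}, \cite{CS}). The symbol $\sum_v$ denotes the sum over the places of a finite extension of $K$ over which all the data are defined, with the usual normalizing weights.

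A proper closed subscheme $Z\subset X$ with ideal sheaf $I$ has a local height $\lambda_Z=\lambda_I\ge0$, which is a function of a point and a place, and $h_Z=\sum_v\lambda_Z$. An {\it $M_K$-constant} is a bounded function of the place that vanishes above all but finitely many places of $K$. Up to $M_K$-constants we have (see \cite{S1})
$$\lambda_{IJ}=\lambda_I+\lambda_J,\qquad\lambda_{I+J}=\min(\lambda_I,\lambda_J),\qquad\lambda_{\Phi^*I}=\lambda_I\circ\Phi,$$
and $\lambda_I\ge\lambda_J$ if $I\subset J$. Here $\Phi^*I$ is the inverse image ideal. Outside $Z$ we have $h_Z=O(\hh+1)$. If $s$ is a non-zero section of $L^D$, the local height $\lambda_s$ of its divisor satisfies $\sum_v\lambda_s=D\hh+O(1)$ outside this divisor.

\subsection{Polynomials of small size}
Let $h$ be the absolute logarithmic height on $\Qb$. For distinct points $P=(a,b)$ and $z=(z_1,z_2)$ of $\Qb^2$, set $h(P)=h(a)+h(b)$ and
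$$\lambda_v(a,z_1)=\log^+\frac1{|a-z_1|_v},\qquad\lambda_v(P,z)=\min\big(\lambda_v(a,z_1),\lambda_v(b,z_2)\big).$$
Then $G(P,z)=\sum_v\lambda_v(P,z)$ equals $h_z(P)$ up to a bounded function of $P$. For integer points it is $\log\gcd(a-z_1,b-z_2)$.

The {\it size} of a polynomial $R\in\Qb[x,y]$ is the maximum of its degree and the heights of its coefficients. An irreducible curve has size at most $U$ if some irreducible equation of it does. In this subsection $U\ge2$, and the implied constants are absolute. The three parts of the next lemma follow from Cramer's rule, from Gelfond's inequality, and from the use of resultants, respectively.

\begin{lemma}\label{size}
\

{\rm a)} The solutions of a homogeneous linear system in at most $U$ unknowns, with coefficients of height at most $U$, have a basis with entries of height at most $U^{O(1)}$.

{\rm b)} Every irreducible factor of a non-zero polynomial of size at most $U$ is proportional to a polynomial of size at most $U^{O(1)}$.

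{\rm c)} If two coprime polynomials of size at most $U$ vanish at $P$, then $h(P)\le U^{O(1)}$. \qed
\end{lemma}

\begin{lemma}\label{liou}
Let $Z\subset\Qb^2$ consist of at most $U$ points of height at most $U$. Let $R$ be a polynomial of degree $D$ and size at most $U$ that vanishes to order at least $\mu_z\ge1$ at each $z\in Z$. If $R(P)\ne0$, then
$$\sum_{z\in Z}\mu_zG(P,z)\le Dh(P)+U^{O(1)}.$$
\end{lemma}

\begin{proof}
Let $P=(a,b)$. Expand $R$ at $z$ if $\lambda_v(P,z)>0$, and at the origin otherwise. This gives, for every $z\in Z$,
$$\log|R(P)|_v\le\rho_v+D\log^+\max(|a|_v,|b|_v)-\mu_z\lambda_v(P,z).$$
Here $\rho_v\ge0$ accounts for all the Taylor coefficients involved, and $\sum_v\rho_v\le U^{O(1)}$. By the product formula,
$$\sum_v\max_{z\in Z}\mu_z\lambda_v(P,z)\le Dh(P)+U^{O(1)}.$$
Let $z_v\in Z$ maximize $\lambda_v(P,z)$. For $z\ne z_v$ the triangle inequality gives $\lambda_v(P,z)\le\lambda_v(z,z_v)$, with an extra term $\log2$ if $v$ is archimedean. Since $\mu_z\le U$ and $\sum_{z\ne z'}G(z,z')\le U^{O(1)}$, the terms with $z\ne z_v$ contribute at most $U^{O(1)}$ in total.
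\end{proof}

The next lemma is a crude form of the quasi-equivalence of heights. For sharper statements obtained by the same method see \cite{Ha}.

\begin{lemma}\label{bal}
Let $R$ be an irreducible polynomial of size at most $U$, with $p=\deg_xR\ge1$ and $q=\deg_yR\ge1$. If $R(a,b)=0$, then
$$p\,h(a)\le3q\,h(b)+U^{O(1)}.$$
\end{lemma}

\begin{proof}
Consider the equation $x^{2p}B-A=SR$, where $A$ and $B$ have bidegree at most $(p-1,3q)$ and $S$ has bidegree at most $(2p-1,2q)$. This is a system of $9pq+3p$ linear equations in $10pq+4p$ unknowns, so it has a non-zero solution of size at most $U^{O(1)}$. Since $\deg_xA<p$, we have $B\ne0$. Since $\deg_xB<p$, the polynomials $B$ and $R$ are coprime.

If $B(a,b)=0$, we are done by Lemma \ref{size}, c). Otherwise $a^{2p}=A(a,b)/B(a,b)$, whence $2p\,h(a)\le p\,h(a)+3q\,h(b)+U^{O(1)}$.
\end{proof}

\subsection{Symmetries of rational functions}
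For a rational function $f$, let $J_f$ be its Julia set and $\mu_f$ its measure of maximal entropy. We use Levin's theorem \cite{L} in the form given in \cite[Corollary 2.4]{DFG}.

\begin{theorem}\label{levin}
Let $f$ be a non-special rational function and $\Delta$ a disc meeting $J_f$. Then only finitely many holomorphic maps $\sigma:\Delta\to\PP^1(\C)$ satisfy $\sigma^{-1}(J_f)=J_f\cap\Delta$ and $\sigma^*\mu_f=\mu_f|_\Delta$. \qed
\end{theorem}

We also need the following theorem of Pakovich \cite[Theorem 4.2]{P2}.

\begin{theorem}\label{pak}
Let $\varphi$ be a rational function of degree $n\ge2$ that is not of the form $\nu_1\circ z^n\circ\nu_2$ with M\"obius transformations $\nu_1,\nu_2$. Then the M\"obius transformations $\sigma$ such that $\varphi\circ\sigma=\nu\circ\varphi$ for some M\"obius transformation $\nu$ form a finite group. \qed
\end{theorem}

\section{Averages of local heights}

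In this section we prove Theorem \ref{main1} and Corollary \ref{main2}. Set $N=\dim X$. The morphism $\Phi$ is finite of degree $d^N$, and it is flat since $X$ is smooth.

Assume that Theorem \ref{main1} fails for some $\eps>0$. As $\overline K$ is countable, we can list the proper closed subsets $Z_1=Y,Z_2,\dots$ of $X$. For every $i\ge1$, choose a point $x_i$ that violates \eqref{aver} with $\ell=c=i$ and satisfies
$$\Phi^k(x_i)\notin Z_1\cup\dots\cup Z_i,\qquad0\le k\le i.$$
Since $h_Y=O(\hh+1)$ outside $Y$, we have $\hh(x_i)\to\infty$.

Consider the functions $\psi$ of a point and a place that are obtained from local heights by taking linear combinations, minima, maxima, and compositions with $\Phi$. Each of them satisfies $\sum_v\psi=O(\hh+1)$ outside a proper closed subset. Therefore, fixing a non-principal ultrafilter $\mathcal U$ on $\mathbb N$, we can define
$$\av\psi=\lim_{i\to\mathcal U}\ \frac1i\sum_{k=0}^{i-1}\frac{\sum_v\psi(\Phi^k(x_i),v)}{d^k\,\hh(x_i)}.$$
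This functional is linear and monotone, and it does not change if $\psi$ is changed by a function bounded by an $M_K$-constant. Moreover,
\begin{equation}\label{rules}
\av{\psi\circ\Phi}=d\av\psi,\qquad\av{\lambda_Y}\ge\eps,\qquad\av{\lambda_s}=D\ \text{ for }\ 0\ne s\in H^0(X,L^D).
\end{equation}
The first equality holds because a shift of $k$ changes the sum over $k$ by two bounded terms.

The local height of a subscheme is bounded by a multiple of the sum of the local heights of its reduced irreducible components. Hence, by Noetherian induction, there is an irreducible subvariety $W\subset Y$ such that
\begin{equation}\label{minimal}
\av{\lambda_W}>0,\qquad\av{\lambda_Z}=0\ \text{ whenever }\ \operatorname{Supp}Z\subsetneq W.
\end{equation}
Let $I$ be the ideal sheaf of $W$, and set
$$I_k=(\Phi^k)^*I,\qquad\phi_k=d^{-k}\,\lambda_W\circ\Phi^k.$$
Then $\av{\phi_k}=\av{\lambda_W}$ for all $k\ge0$. We obtain a contradiction from the following three lemmas.

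\begin{lemma}\label{max}
There is a constant $c$ such that $\av{\max_{k\in S}\phi_k}\le c\sqrt m$ for every set $S$ of $m\ge1$ non-negative integers.
\end{lemma}

\begin{proof}
Let $\pi:\widetilde X\to X$ be the blowup of $I$ and $E$ its exceptional divisor. For large integers $M$ the divisor $A=M\pi^*L-E$ is ample. Since $W$ has codimension at least two, $(\pi^*L)^{N-1}\cdot E=0$. Thus
$$(A^N)\ge M^N(L^N)\big(1-c'M^{-2}\big),$$
where $c'>0$ does not depend on $M$.

By flatness, the blowup of $I_k$ is the base change of $\pi$ by $\Phi^k$. The pullback of $A$ to it is ample and has top self-intersection $d^{kN}(A^N)$. So, as $\mu\to\infty$,
$$\frac{h^0\big(X,L^{Md^k\mu}\otimes I_k^\mu\big)}{h^0\big(X,L^{Md^k\mu}\big)}\longrightarrow\frac{(A^N)}{M^N(L^N)}\ge1-\frac{c'}{M^2}.$$
The right side does not depend on $k$.

Choose $M=O(\sqrt m)$ such that $A$ is ample and $M^2>c'm$. For large and sufficiently divisible $D$, the $m$ subspaces
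$$H^0\big(X,L^D\otimes I_k^{D/(Md^k)}\big)\subset H^0(X,L^D),\qquad k\in S,$$
then contain a common section $s\ne0$. Up to an $M_K$-constant, $\lambda_s\ge(D/M)\max_{k\in S}\phi_k$. Now \eqref{rules} gives $\av{\max_{k\in S}\phi_k}\le M$.
\end{proof}

The other two lemmas are needed only if $W$ is periodic.

\begin{lemma}\label{min}
Assume that $\Phi(W)=W$ and $\Phi^{-1}(W)\ne W$. Then there is $\tau>1$ such that $\av{\min_{0\le j\le k}\phi_j}\le\tau^{-k}$ for all large $k$.
\end{lemma}

\begin{proof}
Let $(\OO,\mm)$ be the local ring of $X$ at the generic point of $W$. We trivialize $L$ at this point. The stalk $B$ of $\Phi_*\OO_X$ there is a free $\OO$-module of rank $d^N$. By flatness, all components of $\Phi^{-1}(W)$ dominate $W$, so they correspond to the maximal ideals of $B$. Thus for $M\ge1$ we have
$$B/\mm^MB=B_M'\times B_M'',\qquad B_M'=\OO/(\Phi^*\mm)^M,$$
where $B_M'$ corresponds to the component $W$, and $B_M''\ne0$ to the remaining ones. Through $\Phi^*$, the ring $B_M'$ is a free $\OO/\mm^M$-module. Its rank $r$ does not depend on $M$, and $r<d^N$.

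For a large integer $b$, we can fix a section $\xi\in H^0(X,L^{db})$ that is a unit in $B_1'$ and is zero in $B_1''$. We can also fix a homomorphism $\Pi:\Phi_*\OO_X\to(L^b)^{\oplus r}$ that induces an isomorphism $B_1'\to(\OO/\mm)^r$. By Nakayama's lemma, $\Pi$ induces isomorphisms $B_M'\to(\OO/\mm^M)^r$ for all $M$. Using the projection formula, define a linear map
\begin{equation}\label{T}
H^0(X,L^{dD})\to H^0(X,L^{D+2bM})^{\oplus r},\qquad s\mapsto(s_1,\dots,s_r)=\Pi\big(\xi^{2M-1}s\big).
\end{equation}
The element $\xi^{2M-1}s$ is zero in $B_M''$. Hence $s_1,\dots,s_r$ are its coordinates in a basis of $B_M'$. Since $\xi$ is a unit in $\OO$, we conclude that in $\OO$
\begin{equation}\label{incl}
s\in(\Phi^*s_1,\dots,\Phi^*s_r)+(\Phi^*\mm)^M.
\end{equation}

Choose $\tau>1$ with $r\tau^N<d^N$, and set $\mu=\lceil\tau^k\rceil$. Starting from $H^0(X,L^{d^k})$, apply \eqref{T} componentwise $k$ times, with $M=\mu d^{k-j}$ at step $j$. After step $j$ the sections have degree $(1+2b\mu j)d^{k-j}$. We obtain a linear map
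$$H^0\big(X,L^{d^k}\big)\to H^0\big(X,L^{1+2b\mu k}\big)^{\oplus r^k}.$$
The source has dimension $\gg d^{kN}$, and the target has dimension $O(r^k\tau^{kN}k^N)$. So for large $k$ the kernel contains a section $s\ne0$.

By \eqref{incl}, at the generic point of $W$ the section $s$ belongs to the ideal
$$\mathfrak a=\sum_{j=0}^kI_j^{\mu d^{k-j}}.$$
The ideal $J=(\mathfrak a:s)$ contains a power of $I$ and is trivial at the generic point of $W$. Therefore $\av{\lambda_J}=0$ by \eqref{minimal}. Since $sJ\subset\mathfrak a$, it follows that
$$\mu d^k\,\av{\min_{0\le j\le k}\phi_j}=\av{\lambda_{\mathfrak a}}\le\av{\lambda_s}+\av{\lambda_J}=d^k.\qedhere$$
\end{proof}

\begin{lemma}\label{comb}
Let $\rho\ge4$ and $q\ge1$ be integers, $n=2\rho^{2q}$, and $\mathcal K=\{\rho^{q+1},\rho^{q+2},\dots,\rho^{2q}\}$. If real numbers $u_0,u_1,\ldots\ge0$ satisfy $u_{j+1}\ge u_j/d$ for all $j$, then
$$\sum_{i,j<n}\min(u_i,u_j)\le\Big(1-\frac1\rho\Big)^qn\sum_{j<n}u_j+n\sum_{j<n}\sum_{k\in\mathcal K}d^{4k/\rho}\min_{j\le i\le j+k}u_i.$$
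\end{lemma}

\begin{proof}
For $t>0$ set
$$S=\{j<n:u_j>t\},\qquad S_k=\{j<n:\min_{j\le i\le j+k}u_i>td^{-4k/\rho}\},$$
and $S'=S\setminus\bigcup_{k\in\mathcal K}S_k$. Let $j\in S'$ and $k\in\mathcal K$. Then $u_i\le td^{-4k/\rho}$ for some $i\in(j,j+k]$. Hence $u_{i'}\le t$ for all indices $i'$ with $i-4k/\rho\le i'\le i$, and in particular $j<i-4k/\rho$. So $(j,j+k]$ contains $4k/\rho$ consecutive integers outside $S'$. It follows that any $2k$ consecutive integers contain such a run, whether or not the first $k$ of them meet $S'$.

Call the intervals $[2\rho^aw,2\rho^a(w+1))$, $w\in\mathbb Z$, blocks of level $a$. Taking $k=\rho^a$ with $q<a\le2q$, we see that of the $\rho$ blocks of level $a-1$ inside a block of level $a$, at least one misses $S'$. Therefore $|S'|\le(1-1/\rho)^qn$, and
$$|S|^2\le\Big(1-\frac1\rho\Big)^qn\,|S|+n\sum_{k\in\mathcal K}|S_k|.$$
It remains to integrate over $t>0$.
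\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We claim that for every $m$ there is a set $S$ of $m$ indices with
\begin{equation}\label{pairs}
\sum_{i,j\in S,\ i<j}\av{\min(\phi_i,\phi_j)}\le1,
\end{equation}
possibly after replacing $\Phi$ by an iterate.

If $W$ is not periodic, then $W\cap\Phi^{-k}(W)\subsetneq W$ for all $k\ge1$. For $i<j$ we have $\min(\phi_i,\phi_j)\le\lambda_{I+I_{j-i}}\circ\Phi^i$ up to an $M_K$-constant. So every term in \eqref{pairs} vanishes by \eqref{minimal}.

Let $W$ have period $l$. Keeping the same functional, replace $\Phi$ and $d$ by $\Phi^l$ and $d^l$, and redefine the $\phi_k$ accordingly. Properties \eqref{rules} and \eqref{minimal} are preserved. Since $W$ is not exceptional, Lemma \ref{min} applies. Fix $\rho\ge4$ with $d^{4/\rho}<\tau$.

Since $\Phi^*I\subset I$, the function $u_j=\max_{i\le j}d^{i-j}\phi_i$ differs from $\phi_j$ by at most an $M_K$-constant. It satisfies $u_{j+1}\ge u_j/d$. Apply Lemma \ref{comb} at every point and place, and then use \eqref{rules} and Lemma \ref{min}. For large $q$ and $n=2\rho^{2q}$ we get
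$$\frac1{n^2}\sum_{i,j<n}\av{\min(\phi_i,\phi_j)}\le\Big(1-\frac1\rho\Big)^q\av{\lambda_W}+\sum_{k>\rho^q}\Big(\frac{d^{4/\rho}}\tau\Big)^k.$$
The right side tends to zero as $q\to\infty$. Hence so does the mean of the left side of \eqref{pairs} over all $m$-element subsets $S$ of $[0,n)$. This proves the claim.

Finally,
$$\sum_{k\in S}\phi_k\le\max_{k\in S}\phi_k+\sum_{i,j\in S,\ i<j}\min(\phi_i,\phi_j).$$
By Lemma \ref{max} and \eqref{pairs}, this yields $m\av{\lambda_W}\le c\sqrt m+1$ for all $m$, contrary to \eqref{minimal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main2}]
By Northcott's theorem, $\hh(x)>0$. Set $u_n=h_Y(\Phi^n(x))/\hh(\Phi^n(x))$, and fix $\eta>0$. For $\eps>0$, take $\ell$ and $Z$ from Theorem \ref{main1}. By \cite{BGT}, the set of $n$ with $\Phi^n(x)\in Z$ is a union of finitely many arithmetic progressions and a set of Banach density zero. No infinite progression occurs, since the orbit is Zariski dense.

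Thus $u_n+\dots+u_{n+\ell-1}\le2\eps\ell$ for all $n$ outside a set of Banach density zero. For such $n$, at most $2\eps\ell/\eta$ of these $\ell$ terms exceed $\eta$. Summing over $n$ in a long interval, we see that $\{n:u_n>\eta\}$ has upper Banach density at most $2\eps/\eta$. Since $\eps$ is arbitrary, this density is zero.
\end{proof}

\begin{remark}\label{charp}
The following example is similar to those in \cite{S2}. Let $p$ be an odd prime, $K=\mathbb F_p(t)$, $f=z^p+z$, and $\Phi=(f,f)$. Let $P=(t,t^2)$ and $Y=\{P\}$. The point $P$ is not exceptional, since $f'=1$. If $n$ is a power of $p$, then $f^n=z^{p^n}+z$. Hence $\Phi^n(P)=P+(t^{p^n},t^{2p^n})$ and $h_Y(\Phi^n(P))\gg p^n$.

The orbit of $P$ is nevertheless Zariski dense. Otherwise the parabola $y=R(x)$, where $R=(x-t)^2+t^2$, would be periodic, as it contains infinitely many points of the orbit. Then $f^l\circ R=R\circ f^l$ for some $l\ge1$. But the monomial $x^{p^l+1}$ occurs only on the right side.
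\end{remark}

\section{Chains of curves}

In this section $f$ and $g$ are non-special complex rational functions of degree $d\ge2$, and $F=(f,g)$. A {\it curve} means an irreducible curve $C\subset\PP^1\times\PP^1$ that is not a vertical or a horizontal line. Let $q$ and $p$ be the degrees of the functions $x$ and $y$ on $C$. We write $e(C)=\min(p,q)$, and we denote by $\gamma(C)$ the genus of the normalization of $C$. Maps between curves are regarded as maps between their normalizations.

For $C_j=F^j(C)$ we denote the corresponding numbers by $q_j,p_j,e_j,\gamma_j$. If $\delta_j$ is the degree of $F^j:C\to C_j$, then
\begin{equation}\label{deg}
q_j=d^jq/\delta_j,\qquad p_j=d^jp/\delta_j.
\end{equation}
The growth of these degrees for a fixed curve is studied in \cite{SY}. We need the following statement, which is uniform in $C$.

\begin{theorem}\label{chain}
For every $\Lambda\ge1$ there is $c=c(f,g,\Lambda)$ with the following property. Let $C$ be a curve with $\Lambda^{-1}\le p/q\le\Lambda$. If $\max(p,q,p_k,q_k)\le d^\ell$ for some $\ell\ge1$ and $k\ge c\ell$, then $C$ is preperiodic under $F$.
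\end{theorem}

We first prove two lemmas. The use of five discs in the first one is an algebraic analogue of an argument in \cite{DFG}. The second one adapts Pakovich's genus estimates for fiber products (\cite{P1}, \cite{P3}).

\begin{lemma}\label{kappa}
There is a constant $\kappa$ such that, for every $t\ge1$, the components of genus at most one of $f^t(x)=f^t(y)$ have total degree at most $\kappa$ in $y$. The same holds for $g$.
\end{lemma}

\begin{proof}
Fix five disjoint discs $\Delta_1,\dots,\Delta_5$ meeting $J_f$. Let $\Sigma_i$ be the set of holomorphic maps $\sigma:\Delta_i\to\PP^1(\C)$ with $f^t\circ\sigma=f^t$ for some $t$. Since $f^{-1}(J_f)=J_f$ and $f^*\mu_f=d\mu_f$, the sets $\Sigma_i$ are finite by Theorem \ref{levin}.

Consider a component of genus at most one on which $x$ has degree $n$. The total ramification of $x$ is at most $2n$, so it is at most $2n/5$ over some $\Delta_i$. A connected component of $x^{-1}(\Delta_i)$ of degree $r\ge2$ carries ramification at least $r-1\ge r/2$. Hence at least $n/5$ connected components have degree one. They are graphs of distinct elements of $\Sigma_i$. Different algebraic components give different elements, so the total degree is at most $5\sum_i|\Sigma_i|$.
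\end{proof}

In particular, if $x$ is a non-constant element of a function field, then this field contains at most $\kappa$ elements $x'$ such that $f^t(x')=f^t(x)$ and $\C(x,x')$ has genus at most one.

\begin{lemma}\label{grow}
There exist $t,B\ge1$ such that every curve $C$ with $e(C)\ge B(\gamma(C)+1)$ satisfies $e(F^t(C))\ge2e(C)$.
\end{lemma}

\begin{proof}
Choose $t$ with $d^t\ge2\kappa^2$, and set $r=d^{2t}$ and $B=3r\cdot r!\,d^t$. Write $e=e(C)$ and $\gamma=\gamma(C)$. Let $E=\C(x,y)$ be the function field of $C$, and let $E_0=\C(f^t(x),g^t(y))$. The extension $E/E_0$ has degree $\delta_t\le r$. By the Riemann--Hurwitz formula it has at most $2\gamma+2r$ branch points, and $E_0$ has genus at most $\gamma$. Therefore the genus $\widetilde\gamma$ of its Galois closure $\widetilde E$ satisfies
$$2\widetilde\gamma-2\le r!\,(4\gamma+2r)<2e/d^t.$$

Let $x'$ be a conjugate of $x$ over $E_0$. Then $f^t(x')=f^t(x)$, so $[\widetilde E:\C(x,x')]\ge e/d^t$. By the Riemann--Hurwitz formula and the displayed inequality, $\C(x,x')$ has genus at most one. Thus $x$ has at most $\kappa$ conjugates over $E_0$, and so does $y$. Hence $\delta_t\le\kappa^2$, and the lemma follows from \eqref{deg}.
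\end{proof}

\begin{proof}[Proof of Theorem \ref{chain}]
The implied constants below depend only on $f$, $g$, and $\Lambda$.

We show first that the degrees in the middle of the chain are bounded. We have $\delta_j(\gamma_j-1)\le\gamma_0-1<pq$. By \eqref{deg}, this gives
$$\gamma_j\le1+d^{\ell-j}e_j.$$
Suppose that $d^{j-\ell}\ge2B$ and $e_j\ge4B$. Then $B(\gamma_j+1)\le2B+e_j/2\le e_j$, so Lemma \ref{grow} applies to $C_j$. By induction, $e_{j+it}\ge2^ie_j$ for all $i\ge0$. If $j\le k$, take the largest $i$ with $j+it\le k$. One application of $F$ divides $e$ by at most $d$, so $2^id^{-t}\le e_k\le d^\ell$. Hence $k-j=O(\ell)$.

Consequently, with $B_1=4B\Lambda$, there is an interval $\mathcal J$ of length at least $k-O(\ell)$ such that
$$p_j,q_j\le B_1,\qquad\gamma_j\le B_1^2,\qquad j\in\mathcal J.$$

Fix $u$ with $d^u/B_1>\max(4B_1^2,\kappa B_1)$. For $j,j+u\in\mathcal J$, let $\varphi_j:C_j\to C_{j+u}$ be the map induced by $F^u$. Its degree $\delta$ is at least $d^u/B_1$. We note three properties.

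(i) We have $\gamma_{j+u}\le1$. Indeed, $\delta(\gamma_{j+u}-1)\le\gamma_j-1<\delta$.

(ii) Every critical value of $x$ on $C_{j+u}$ is a critical value of $f^u$, and similarly for $y$ and $g^u$. Indeed, let $w\in C_{j+u}$ be a critical point of $x$ such that $f^u$ is unramified over $x(w)$. Since $f^u\circ x=x\circ\varphi_j$, the function $x$ on $C_j$ has ramification at least $\delta$ on $\varphi_j^{-1}(w)$. But its total ramification is $2\gamma_j-2+2q_j\le4B_1^2<\delta$.

(iii) If $\gamma_j\le1$, then $\varphi_j$ is not a Galois covering. Otherwise its deck transformations $\zeta$ would give at least $\delta/B_1>\kappa$ distinct functions $x\circ\zeta$ on $C_j$ with $f^u(x\circ\zeta)=f^u(x)$, contrary to Lemma \ref{kappa}.

Now let $j-2u$ and $j+u$ belong to $\mathcal J$. By (i), the curves $C_{j-u}$, $C_j$, $C_{j+u}$ have genus at most one. A map between curves of genus one is Galois, so (iii) implies that $\gamma_j=\gamma_{j+u}=0$.

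Up to a M\"obius change of the variable, there are only finitely many rational functions of degree at most $B_1$ with critical values in a given finite set. By (ii), the curves $C_j$ and $C_{j+u}$ therefore have birational parametrizations
$$(X_1,\,Y_1\circ\sigma_1),\qquad(X_2,\,Y_2\circ\sigma_2),$$
where $X_1,Y_1,X_2,Y_2$ belong to a fixed finite set of rational functions, and $\sigma_1,\sigma_2$ are M\"obius transformations. In these coordinates $\varphi_j$ is a rational function $\varphi$. Setting $\psi=\sigma_2\circ\varphi\circ\sigma_1^{-1}$, we have
$$X_2\circ\varphi=f^u\circ X_1,\qquad Y_2\circ\psi=g^u\circ Y_1.$$
These equations leave finitely many possibilities for $\varphi$ and $\psi$. For given $\varphi$ and $\psi$, the possible $\sigma_1$ lie in one coset of the group from Theorem \ref{pak}. This group is finite, because $\varphi$ is not Galois.

Thus $C_j$ belongs to a finite set of curves depending only on $f$, $g$, and $\Lambda$. This holds for at least $k-O(\ell)$ values of $j$. If $c$ is large enough, two of these curves coincide, and $C$ is preperiodic.
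\end{proof}

\section{The exceptional set for non-special $f$ and $g$}

In this section we prove Theorem \ref{main3}. All constants, including the thresholds meant by ``large $n$'', depend only on $f,g,Q,\eps$, and not on $P$. Write
$$P=(a,b),\qquad P_n=F^n(P)=(a_n,b_n),\qquad H=\max(1,\hh(P)).$$
Since the orbit is Zariski dense, $a$ and $b$ are not preperiodic.

\subsection{Reductions}
Conjugating $f$, we may assume that $\infty$ is a periodic point whose cycle does not contain $\alpha$. We do the same for $g$ and $\beta$. Then the points $P_n$ and all iterated preimages of $Q$ lie in $\Qb^2$. After halving $\eps$, it is enough to bound the counting function of the set
$$\mathcal E=\{n:\ G(P_n,Q)>\eps d^nH\}.$$

There are at most two $n$ with $a_n=\alpha$ or $b_n=\beta$. For the other $n$ we have
$$G(P_n,Q)\le\min\big(h(a_n-\alpha),h(b_n-\beta)\big)\le d^n\min\big(\hh_f(a),\hh_g(b)\big)+O(1).$$
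So $|\mathcal E|=O(1)$ unless $\hh_f(a)$ and $\hh_g(b)$ are both at least $\eps H/2$. We may therefore assume that for large $n$
\begin{equation}\label{large}
\eps d^nH/3\le h(a_n),\ h(b_n)\le2d^nH.
\end{equation}

Let $A_k$ and $B_k$ be the fibers $f^{-k}(\alpha)$ and $g^{-k}(\beta)$, counted with multiplicities, and let $Z_k=A_k\times B_k$. Their points have height $O(1)$. By \eqref{large}, for large $n$ the numbers $a_n$ and $b_n$ lie in none of these fibers. We can write
$$f^k(x)-\alpha=\frac1{S(x)}\prod_{z\in A_k}(x-z),$$
where $S$ has degree at most $d^k$ and size $O(d^k)$. Since $\log^+|x|_v\le\log^+|x-z|_v+\log^+|z|_v$, up to $\log2$ at archimedean places, we get
\begin{equation}\label{pull}
\lambda_v(f^k(x),\alpha)\le\sum_{z\in A_k}\lambda_v(x,z)+c_{k,v},\qquad c_{k,v}\ge0,\quad\sum_vc_{k,v}\le d^{O(k+1)}.
\end{equation}
The same holds for $g$. For non-negative numbers $\min(\sum_iu_i,\sum_jw_j)\le\sum_{i,j}\min(u_i,w_j)$, so for large $n$ and all $k\ge0$
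\begin{equation}\label{pull2}
G(P_{n+k},Q)\le\sum_{z\in Z_k}G(P_n,z)+d^{O(k+1)}.
\end{equation}

Call a point {\it free} for $f$ if it is not periodic and is not a critical value of any iterate of $f$. We now reduce to the case where $\alpha$ and $\beta$ are free.

The backward orbit of $\alpha$ contains only finitely many points that are not free. Indeed, it contains at most one cycle, and an infinite critical orbit passes through $\alpha$ at most once. Furthermore, at each point $z$ of this backward orbit the local degree of $f^j$ is $o(d^j)$. Otherwise all but finitely many of the points $f^i(z)$ would be totally ramified for $f$. There are at most two totally ramified points, so the orbit of $z$ would enter a completely invariant cycle, and $\alpha$ would be exceptional.

Hence we can fix $j$ such that the non-free points of $A_j$ and $B_j$ have total multiplicity at most $\eps d^j/3$. Let $Z'\subset Z_j$ consist of the pairs of free points. Each non-free point contributes at most $h(P_n)+O(1)$ when \eqref{pull} is summed over $v$. Thus
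$$G(P_{n+j},Q)\le\sum_{z\in Z'}G(P_n,z)+\frac\eps3d^{n+j}H+O(1).$$
If $n$ is large and $n+j\in\mathcal E$, it follows that $G(P_n,z)>\eps d^{n-j}H/3$ for some $z\in Z'$. So it is enough to treat each of the finitely many points of $Z'$ in place of $Q$, with a smaller $\eps$.

From now on $\alpha$ and $\beta$ are free. Then the sets $Z_k$ are pairwise disjoint, and $Z_k$ consists of $d^{2k}$ distinct points.

\subsection{Curves of small size through points of the orbit}

\begin{lemma}\label{cluster}
There exist $m\ge2$ and $c_1\ge1$ with the following property. If $n=n_1<\dots<n_m$ belong to $\mathcal E$ and $\ell=n_m-n_1\le n/c_1$, then $P_n$ lies on an irreducible curve of size at most $d^{c_1\ell}$.
\end{lemma}

\begin{proof}
Choose $m\geq 2$ such that $m\eps\ge M+1$, where $M=\lceil\sqrt{2m}\,\rceil$. Set $k_i=n_i-n$. Vanishing to order $d^{\ell-k_i}$ at all points of $Z_{k_i}$, for $1\le i\le m$, imposes at most $md^{2\ell}$ linear conditions on a polynomial. The space of polynomials of degree at most $Md^\ell$ has larger dimension. By Lemma \ref{size}, a), there is a non-zero solution $R$ of degree at most $Md^\ell$ and size at most $d^{O(\ell)}$.

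Suppose that $R(P_n)\ne0$. Then \eqref{pull2} and Lemma \ref{liou} give
\begin{align*}
m\eps d^{n+\ell}H&\le\sum_{i=1}^md^{\ell-k_i}G(P_{n_i},Q)\\
&\le\sum_{i=1}^m\sum_{z\in Z_{k_i}}d^{\ell-k_i}G(P_n,z)+d^{O(\ell)}\le Md^{n+\ell}H+d^{O(\ell)}.
\end{align*}
Hence $n=O(\ell)$, which is impossible if $c_1$ is large. Thus $R(P_n)=0$, and we apply Lemma \ref{size}, b).
\end{proof}

\begin{lemma}\label{gap}
There exists $c_2\ge1$ with the following property. If $\ell\ge1$, $k\ge1$, and both $P_n$ and $P_{n+k}$ lie on irreducible curves of size at most $d^\ell$, then either $k\le c_2\ell$ or $k\ge n/c_2$.
\end{lemma}

\begin{proof}
Suppose that $c_2\ell<k<n/c_2$. By \eqref{large}, if $c_2$ is large, then $h(a_n)$ and $h(b_n)$ are more than twice as large as each of the bounds $d^{O(k)}$ and $d^{O(\ell)}$ occurring below.

Let $C\ni P_n$ and $C'\ni P_{n+k}$ be the given curves, and let $R$ and $R'$ be their equations of size at most $d^\ell$. The curve $C$ is not a vertical or a horizontal line, since otherwise $a_n$ or $b_n$ would have height at most $d^{O(\ell)}$. Apply Lemma \ref{bal} to $R$, and also with the variables interchanged. Together with \eqref{large}, this gives $\Lambda^{-1}\le p/q\le\Lambda$, where $\Lambda$ depends only on $\eps$.

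Clearing denominators in $R'(f^k(x),g^k(y))$, we obtain a non-zero polynomial of size at most $d^{O(k)}$ that vanishes at $P_n$. By Lemma \ref{size}, c), it is divisible by $R$. Hence $F^k(C)=C'$. If $c_2$ is large, Theorem \ref{chain} shows that $C$ is preperiodic. This is impossible, because $C$ contains the point $P_n$, whose orbit is Zariski dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Fix $\theta$ with $0<\theta<\min(1/c_1,1/c_2)$, and let $T'\ge2$. Split the elements of $\mathcal E\cap[T',(1+\theta)T']$ into consecutive groups of $m$, leaving fewer than $m$ elements over. The diameter of each group lies between $1$ and $\theta T'$.

Fix an integer $r\ge0$, and consider the groups whose diameter lies in $[2^r,2^{r+1})$. If $n$ is the first element of such a group, then by Lemma \ref{cluster} the point $P_n$ lies on an irreducible curve of size at most $d^{c_12^{r+1}}$. The first elements of two such groups differ by at least $2^r$ and by less than $T'/c_2$. By Lemma \ref{gap}, they therefore differ by at most $c_1c_22^{r+1}$. So there are at most $2c_1c_2+1$ such groups.

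Only $O(\log T')$ values of $r$ occur. Hence $[T',(1+\theta)T']$ contains $O(\log T')$ elements of $\mathcal E$. Since $[2,T]$ is covered by $O(\log T)$ intervals of this form with $T'\le T$, the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGT} J. Bell, D. Ghioca, T. Tucker, {\it The dynamical Mordell--Lang problem for Noetherian spaces}, Funct. Approx. Comment. Math. 53 (2015), 313--328.

\bibitem{BG} E. Bombieri, W. Gubler, {\it Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{BCZ} Y. Bugeaud, P. Corvaja, U. Zannier, {\it An upper bound for the G.C.D. of $a^n-1$ and $b^n-1$}, Math. Z. 243 (2003), 79--84.

\bibitem{CS} G. Call, J. Silverman, {\it Canonical heights on varieties with morphisms}, Compositio Math. 89 (1993), 163--205.

\bibitem{DFG} R. Dujardin, C. Favre, T. Gauthier, {\it When do two rational functions have locally biholomorphic Julia sets?}, arXiv:2201.04116.

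\bibitem{Ha} P. Habegger, {\it Quasi-equivalence of heights and Runge's theorem}, in: Number theory -- Diophantine problems, uniform distribution and applications, Springer, 2017.

\bibitem{H} K. Huang, {\it Generalized greatest common divisors for orbits under rational functions}, arXiv:1702.03881.

\bibitem{L} G. Levin, {\it Symmetries on Julia sets}, Mat. Zametki 48 (1990), no. 5, 72--79.

\bibitem{M1} Y. Matsuzawa, {\it Vojta's conjecture, heights associated with subschemes, and primitive prime divisors in arithmetic dynamics}, arXiv:2012.04693.

\bibitem{M2} Y. Matsuzawa, {\it Existence of arithmetic degrees for generic orbits and dynamical Lang--Siegel problem}, arXiv:2407.03097.

\bibitem{M3} Y. Matsuzawa, {\it Growth of generalized greatest common divisors along orbits of self-rational maps on projective varieties}, arXiv:2507.05027.

\bibitem{P1} F. Pakovich, {\it On algebraic curves $A(x)-B(y)=0$ of genus zero}, Math. Z. 288 (2018), 299--310.

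\bibitem{P2} F. Pakovich, {\it Finiteness theorems for commuting and semiconjugate rational functions}, Conform. Geom. Dyn. 24 (2020), 202--229.

\bibitem{P3} F. Pakovich, {\it Tame rational functions: decompositions of iterates and orbit intersections}, J. Eur. Math. Soc. 25 (2023).

\bibitem{SY} S. Saleh, J. W. Yap, {\it Degree growth of iterates of curves and likely intersections}, arXiv:2609.20580.

\bibitem{S1} J. Silverman, {\it Arithmetic distance functions and height functions in Diophantine geometry}, Math. Ann. 279 (1987), 193--216.

\bibitem{S2} J. Silverman, {\it Common divisors of $a^n-1$ and $b^n-1$ over function fields}, New York J. Math. 10 (2004), 37--43.

\bibitem{S3} J. Silverman, {\it Generalized greatest common divisors, divisibility sequences, and Vojta's conjecture for blowups}, Monatsh. Math. 145 (2005), 333--350.

\bibitem{V} {\it A classical proof of Vojta's conjecture for blowups of abelian surfaces and Silverman's GCD conjecture for elliptic divisibility sequences}, preprint, arXiv:2612.27652.

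\end{thebibliography}

\end{document}
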